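\documentclass{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,algorithm,algorithmic}

\newcommand{\CL}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Attaining the Communication Lower Bounds for Eigenproblems\\ and the SVD with Logarithmic Precision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An eigensolver pays for arithmetic and for moving data. In the provable algorithms for the nonsymmetric eigenproblem, both costs exceed those of matrix multiplication by factors that grow with the accuracy requested. We remove these factors. For every $n\times n$ matrix and every fast memory size $M\le n^2$, a randomized algorithm computes a Schur form with backward error $\delta$ in $O(n^3)$ operations, moving $O(n^3/\sqrt M)$ words in $O(n^3/M^{3/2})$ messages, with $O(\log(n/\delta))$ bits of precision. The constants are absolute for all $\delta\ge\exp(-n^{1/25})$. We also give cache-oblivious and parallel versions, and a version whose leading cost is $O(\log\log(n/\delta))$ fast matrix multiplications at the same precision. The results extend to pencils, Hermitian matrices and the SVD.
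\end{abstract}

\section{Introduction}\label{intro}

The cost of a dense eigensolver consists of its floating point operations and its communication, which is counted in words (\emph{bandwidth cost}) and in messages (\emph{latency cost}). With a fast memory of size $M$, conventional multiplication of $n\times n$ matrices must move $\Omega(n^3/\sqrt M)$ words in $\Omega(n^3/M^{3/2})$ messages. On $P$ processors with $O(n^2/P)$ memory each, the bounds are $\Omega(n^2/\sqrt P)$ words and $\Omega(\sqrt P)$ messages \cite{HK,ITT}. They extend to most $O(n^3)$ algorithms of linear algebra \cite{BDHS}.

The main result of Ballard, Demmel and Dumitriu \cite{BDD} is that randomized spectral divide-and-conquer attains these bounds for the Schur form. Their cost analysis treats the number of iterations in a split as a constant, although it depends on the accuracy, and it assumes that the splits are balanced. Their algorithm may also stop at a block triangular form. Later algorithms succeed on every input \cite{BGVKS,Col1}, but they perform a polylogarithmic number of dense matrix operations, and so they miss the lower bounds by that factor.

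In this paper we attain the bounds on every input. Given $A\in\mathbb C^{n\times n}$ with $\|A\|\le1$ and $\delta,p\in(0,1/2)$, our algorithms return $Q$ and an upper triangular $T$ such that, with probability at least $1-p$,
\begin{equation}\label{goal}
\|A-QTQ^H\|\le\delta,\qquad \|Q^HQ-I\|\le\delta .
\end{equation}
They work in floating point arithmetic with $O(L)$ bits, where
\[
\nu=\frac{10n}{\delta p},\qquad L=\log_2\nu .
\]
In more detail, we prove the following. The first three items assume $L=O(n^{1/25})$. Outside this range the whole computation costs only a fixed power of $\log(1/\delta p)$.
\begin{itemize}
\item For every $M\le n^2$, it suffices to use $O(n^3)$ operations, $O(n^3/\sqrt M)$ words and $O(n^3/M^{3/2})$ messages (Theorem~\ref{seq}). All multiplications are conventional if $M\le n^2/\log^2n$. For larger $M$, Strassen's method is used inside fast memory, to save a logarithm in the operation count only.
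\item A single cache-oblivious algorithm, which also uses Strassen's method, moves $O(n^3/\sqrt M)$ words for all $M\le n^2$ at once (Theorem~\ref{obl}). A cache-oblivious eigensolver was conjectured in \cite{BDD}, by way of spectral divide-and-conquer.
\item On $P\le n^2/L^6$ processors, $O(n^2\log P/\sqrt P)$ words suffice. So do $O(\sqrt P\log P)$ messages, except in a window of polylogarithmic width around $P=n$ (Theorem~\ref{par}). These are the costs that \cite{BDD} assigns to one QR factorization.
\item If matrices can be multiplied stably in $O(n^{\omega_0})$ operations with $\omega_0>2$, then $O(n^{\omega_0}\log L+n^2L^6)$ operations suffice (Theorem~\ref{fast}).
\end{itemize}
The same bounds hold for the generalized Schur form of any square pencil, for Hermitian diagonalization and for the SVD. Table~\ref{cmp} compares them with the best earlier results known to us.

\begin{table}[ht]\centering
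\begin{tabular}{|l|c|c|c|}\hline
 & \# operations & \# words moved & \# bits\\ \hline\hline
Banks et al.\ \cite{BGVKS} & $O(n^{\omega_0}L^2)$ & $O(n^3L^2/\sqrt M)$ & $O(L^4\log n)$\\
Colbrook \cite{Col1} & $O(n^3L^2)$ & $O(n^3L^2/\sqrt M)$ & $O(L)$\\ \hline
Theorem~\ref{seq} & $O(n^3)$ & $O(n^3/\sqrt M)$ & $O(L)$\\
Theorem~\ref{fast} & $O(n^{\omega_0}\log L+n^2L^6)$ & & $O(L)$\\ \hline
\end{tabular}
\caption{Provable algorithms for the nonsymmetric eigenproblem. The word counts in the first two rows are those obtained by running the algorithms with conventional communication-avoiding kernels.}\label{cmp}
\end{table}

We do not divide the spectrum. We reduce the matrix to block Hessenberg form, tear it in two, and repair the tear by rank-one updates. All iteration then takes place on scalar equations, which involve little data. Tearing is usually avoided for nonsymmetric matrices because the pieces can be far worse conditioned than the whole. We show that a few small random perturbations make every intermediate problem polynomially conditioned, and that rounding errors then add instead of multiplying.

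Section~\ref{reg} proves the probabilistic estimates. Section~\ref{dc} presents and analyzes the algorithm. Section~\ref{band} treats band reduction, Section~\ref{cost} proves the cost bounds, and Section~\ref{conc} lists what remains open.

\paragraph{Conventions.}
Norms are spectral norms and $\Lambda(N)$ is the spectrum of $N$. The letter $K$ always denotes a number with $K\ge\nu$, and exponents written $O(1)$ are absolute. \emph{With high probability} (w.h.p.) means with probability at least $1-\nu^{-5}$. A \emph{random} matrix, vector or scalar has independent entries uniform on the square $|\mathrm{Re}\,z|,|\mathrm{Im}\,z|\le1/(2n)$, so its norm is at most $1$. The algorithm uses these entries truncated to working precision, which is one more rounding error.

The unit roundoff is $u=\nu^{-C}$ for a large absolute constant $C$, and overflow and underflow are ignored. Comparisons, square roots and drawing a random word count as operations. We use two kernels. Matrix multiplication has error at most $n^{O(1)}u\|X\|\|Y\|$. QR factorization of $Y$ returns $\hat Q$ and $R$ with $Y+E=QR$, where $Q$ is unitary, $\|E\|\le n^{O(1)}u\|Y\|$ and $\|\hat Q-Q\|\le n^{O(1)}u$. Conventional algorithms have these properties with $\omega_0=3$ \cite{Hig}. Such kernels exist with cost $O(n^{\omega_0})$ for Strassen's exponent $\omega_0=\log_27$, and for every $\omega_0$ above the exponent of matrix multiplication \cite{DDHK,DDH}.

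\section{Randomized Regularization}\label{reg}

All square matrices in this section have order at most $n$.

\begin{definition}
A matrix $N$ is \emph{$K$-regular} if $\|N\|\le K$, its eigenvalues are at mutual distance at least $1/K$, and it has an eigenvector matrix of condition number at most $K$.
\end{definition}

For such a matrix, $\|(z-N)^{-1}\|\le K/\dist(z,\Lambda(N))$. If $V$ is any eigenvector matrix, with columns $v_j$, and $\Pi_j$ are the spectral projectors, then
\begin{equation}\label{rows}
\text{row $j$ of $V^{-1}$ has norm } \|\Pi_j\|/\|v_j\| .
\end{equation}

\begin{lemma}\label{pert}
Let $N$ be $K$-regular and $\|E\|\le1/(4K^2)$. Then the eigenvalues of $N+E$ can be matched with those of $N$ to within $1/(4K)$, its spectral projectors have norm at most $2K$, and it is $2K^2$-regular.
\end{lemma}
\begin{proof}
On the circles of radius $1/(2K)$ about the eigenvalues of $N$, the resolvent of $N$ has norm at most $2K^2$. Hence that of $N+tE$ has norm at most $4K^2$ for $0\le t\le1$. Each circle therefore encloses one eigenvalue of $N+E$, whose projector has norm at most $2K$. The Bauer--Fike theorem places this eigenvalue within $1/(4K)$ of the center. Now apply \eqref{rows} with unit columns.
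\end{proof}

We measure regularity by a single integral. If $Y$ has at least as many rows as columns, and $s_1\le s_2\le\cdots$ are its singular values, put
\[
\phi(Y)=\max\{1,\;1/s_1,\;1/(s_1s_2)\},
\]
omitting undefined terms. By interlacing, deleting columns does not increase $\phi$. Deleting zero rows does not change it. For square $Y$ we have $\phi(Y)=\max\{1,\|Y^{-1}\|,\|\wedge^2Y^{-1}\|\}$, so $\phi$ is submultiplicative and invariant under transposition. For $\|N\|\le10$ put
\[
\Phi(N)=\int_{|z|\le11}\phi(z-N)^{3/2}\,d\mathrm{Area}(z).
\]

\begin{lemma}\label{equiv}
Let $\|N\|\le10$. If $N$ is $K$-regular, then $\Phi(N)\le K^{O(1)}$. If $\Phi(N)\le K$, then $N$ is $K^3$-regular.
\end{lemma}
\begin{proof}
If $N$ is $K$-regular, at most one eigenvalue is at distance less than $1/(2K)$ from $z$. So $\phi(z-N)\le2K^3\max\{1,1/\dist(z,\Lambda(N))\}$, and the first claim follows since $|z|^{-3/2}$ is locally integrable.

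Let $\Phi(N)\le K$ and $r=1/K$. Suppose that two eigenvalues $\lambda,\lambda'$, counted with multiplicity, are within $r$. Weyl's inequality gives $s_1s_2\le|z-\lambda||z-\lambda'|\le2r^2$ for the matrix $z-N$ when $|z-\lambda|\le r$. Then $\Phi(N)\ge\pi r^2(2r^2)^{-3/2}>K$, a contradiction. Next, write the projector $\Pi$ of $\lambda$ as a contour integral over the circle of radius $t$, and integrate over $0<t<r$. This gives
\[
2\pi r\|\Pi\|\le\int_{|z-\lambda|\le r}\|(z-N)^{-1}\|\,d\mathrm{Area}(z)\le K .
\]
So $\|\Pi\|\le K^2$, and \eqref{rows} applies.
\end{proof}

The next lemma is the key estimate. It says that a matrix is not much closer to singular than its nonrandom columns are.

\begin{lemma}\label{cols}
Let $Y=[Y_1,\;Y_2+\tau G]$ be square, where $Y_1,Y_2$ are fixed and of norm at most $K$, $G$ is random, and $1/K\le\tau\le1$. Then $\E\,\phi(Y)^{3/2}\le K^{O(1)}\phi(Y_1)^{3/2}$.
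\end{lemma}
\begin{proof}
We may assume that $Y_1$ has full rank. Let $[Q_1,Q_2]$ be unitary with $Y_1=Q_1R$, and put $B=Q_1^H(Y_2+\tau G)$ and $\Gamma=Q_2^H(Y_2+\tau G)$. Then
\[
[Q_1,Q_2]^HY=\begin{bmatrix}I&0\\0&\Gamma\end{bmatrix}\begin{bmatrix}I&B\\0&I\end{bmatrix}\begin{bmatrix}R&0\\0&I\end{bmatrix},
\]
so $\phi(Y)\le(K+2)^2\phi(\Gamma)\phi(Y_1)$. Let $d_j$ be the distance from column $j$ of $\Gamma$ to the span of the other columns. Let $d_{ij}$ be the distance from column $i$ to the span of the columns other than $i$ and $j$. Row $j$ of $\Gamma^{-1}$ has norm $1/d_j$, and the wedge product of rows $i$ and $j$ has norm $1/(d_{ij}d_j)$. Hence
\[
\phi(\Gamma)\le1+\sum_j\frac1{d_j}+\sum_{i<j}\frac1{d_{ij}d_j}.
\]
Each distance is at least $|y^H(c+\tau g)|$, where $c+\tau g$ is the relevant column of $Y$ and $y$ is a unit vector determined by the spanning columns. Some entry of $y$ has modulus at least $n^{-1/2}$. Integrating over that entry of $g$ gives $\E|y^H(c+\tau g)|^{-3/2}\le K^{O(1)}$. For the product $d_{ij}d_j$, integrate first over column $j$, on which $d_{ij}$ does not depend, and then over column $i$.
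\end{proof}

We say that $H$ has \emph{lower bandwidth} $b$ if $H_{ij}=0$ for $i>j+b$. We write $G_b$ for a matrix of lower bandwidth $b$ whose other entries are random.

\begin{corollary}\label{three}
Let $1/K\le\tau\le1$, and suppose that the matrices below always have norm at most $10$. Each of the following is $K^{O(1)}$-regular w.h.p.:
\begin{itemize}
\item[(a)] $A+\tau G$, where $A$ is fixed and $G$ is random;
\item[(b)] a fixed $K$-regular matrix $N$, with some of its columns replaced by fixed vectors plus independent random vectors;
\item[(c)] the principal submatrix $H'[I,I]$, where $I$ is an interval, $H'=H+\tau G_b$, $H$ is fixed with lower bandwidth $b$, and $H'$ is $K$-regular for every value of $G_b$.
\end{itemize}
\end{corollary}
\begin{proof}
By Lemma~\ref{equiv} and Markov's inequality it suffices to show that $\E\Phi\le K^{O(1)}$. For (a), use Lemma~\ref{cols} with $Y_1$ empty. For (b), let $Y_1$ consist of the unchanged columns of $z-N$, so that $\phi(Y_1)\le\phi(z-N)$.

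For (c), let $I=[i,j]$ and $B=H'[1{:}j,1{:}j]$. Every entry in the last $b$ columns of $B$ is randomly perturbed. The other columns of $z-B$ are columns of $z-H'$ with zero rows deleted. Conditioning on those columns and using Lemma~\ref{cols} gives $\E\Phi(B)\le K^{O(1)}\E\Phi(H')$. Likewise, every entry in the first $b$ rows of $H'[I,I]$ is randomly perturbed, and the other rows of $z-H'[I,I]$ are rows of $z-B$ with zero columns deleted. The transposed lemma gives $\E\Phi(H'[I,I])\le K^{O(1)}\E\Phi(B)$.
\end{proof}

In (c) the lemma is used only twice, wherever $I$ lies. This is why the conditioning will not deteriorate with the depth of the recursion. Finally, a randomized rank-one update moves the spectrum away from any given point.

\begin{lemma}\label{sep}
Let $B$ be $K$-regular, $|z|\le K$ and $1/K\le\tau\le1$. Let $x=x^0+\tau g$ and $y=y^0+\tau g'$, where $x^0,y^0$ are fixed and of norm at most $K$, and $g,g'$ are independent and random. Then $\dist(z,\Lambda(B+xy^T))\ge K^{-O(1)}$ w.h.p.
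\end{lemma}
\begin{proof}
Let $\mu$ be an eigenvalue of $B$ nearest to $z$. The others are at distance at least $1/(4K)$ from the disk $|\zeta-z|\le1/(4K)$. On this disk $Y(\zeta)=(\zeta-\mu)(\zeta-B)^{-1}$ is analytic and bounded by $K^{O(1)}$. The same holds for
\[
f(\zeta)=\zeta-\mu-y^TY(\zeta)x=\det(\zeta-B-xy^T)\Big/\prod_{\mu'\in\Lambda(B)\setminus\{\mu\}}(\zeta-\mu').
\]
Since $Y(z)$ has the eigenvalue $1$, some entry $(i,j)$ of it has modulus at least $1/n$. Given the other random entries, $f(z)=\alpha(g'_i+\alpha_1)(g_j+\alpha_2)+\alpha_3$ with $|\alpha|\ge\tau^2/n$. Both variables have density at most $n^2$, so $|f(z)|\ge|\alpha|t^2$ except with probability $2\pi n^2t^2$. Take $t=\nu^{-4}$. By Cauchy's estimate for $f'$, there is then no zero of $f$ within $K^{-O(1)}$ of $z$.
\end{proof}

\section{Divide-and-Conquer by Low-Rank Updates}\label{dc}

From now on $K$ and $1/\epsilon$ are fixed powers of $\nu$. To compute something \emph{to within $\epsilon$} means to compute it with absolute error at most $\epsilon$, provided the exponent $C$ in $u=\nu^{-C}$ is large enough in terms of these powers.

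\subsection{Cauchy-like matrices}

Let $d\in\mathbb C^m$ and $d'\in\mathbb C^{m'}$ have no entry in common, and write $D=\diag(d)$, $D'=\diag(d')$. For \emph{generators} $X,Y$ with $\beta$ columns each, the matrix
\[
\CL(d,d';X,Y)=\left[\frac{(XY^T)_{ij}}{d'_j-d_i}\right]
\]
is the unique solution of $SD'-DS=XY^T$. Its transpose is $\CL(d',d;-Y,X)$. Let $S_1=\CL(d,d';X_1,Y_1)$ and $S_2=\CL(d',d'';X_2,Y_2)$, where $d$ and $d''$ also have no entry in common. Since $S_1S_2D''-DS_1S_2=X_1Y_1^TS_2+S_1X_2Y_2^T$, we have the standard rule \cite{Pan}
\begin{equation}\label{prod}
S_1S_2=\CL\big(d,d'';\,[X_1,\;S_1X_2],\,[S_2^TY_1,\;Y_2]\big).
\end{equation}

\begin{lemma}\label{mult}
Let $m,m'\le\nu^{O(1)}$, $\beta=O(\min(m,m'))$, and let $Z$ be $m'\times\beta$. Suppose that all entries of $d,d',X,Y,Z$ have modulus at most $K$, and that $|d_i-d'_j|\ge1/K$ for all $i,j$. Then $\CL(d,d';X,Y)Z$ can be computed to within $\epsilon$, in $O((m+m')\beta)$ storage, by a \emph{dense method} in $O(mm'\beta^{\omega_0-2})$ operations, or by a \emph{tree method} in $O((m+m')\beta^{\omega_0-1}L^2)$ operations.
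\end{lemma}
\begin{proof}
The dense method forms and applies the $\beta\times\beta$ blocks one at a time.

The tree method uses the $O(L)$ dyadic grids with cell sides $h$ from about $4K$ down to about $1/(4K)$. Call two cells adjacent if they are equal or touch. Assign the pair $(i,j)$ to the coarsest grid in which the cells of $d_i$ and $d'_j$ are not adjacent. In each grid a cell is paired with at most $27$ others, and the pairs of nonempty cells are found by sorting.

Consider two paired cells, let $s$ be the larger of their numbers of points, and let $o$ be the center of the second. If $s<\beta$, form and apply the corresponding block directly, in $O(\beta s^{\omega_0-1})=O(s\beta^{\omega_0-1})$ operations. Otherwise, since $|d'_j-o|\le h/\sqrt2$ and $|d_i-o|\ge3h/2$, it suffices to keep $O(L)$ terms of
\[
\frac1{d'_j-d_i}=-\frac1h\sum_{t\ge0}\Big(\frac h{d_i-o}\Big)^{t+1}\Big(\frac{d'_j-o}h\Big)^t .
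\]
Each term contributes a product $\tilde X(\tilde Y^T\tilde Z)$ of row-scaled pieces of $X,Y,Z$, which costs $O(s\beta^{\omega_0-1})$. Summing over terms, cells and grids gives the count. In both methods the result is a sum of $\nu^{O(1)}$ products of a bounded number of factors, each of size $\nu^{O(1)}$ and computed with error $\nu^{O(1)}u$.
\end{proof}

\subsection{Basic update algorithms}

Consider $D+ac^T$ of order $m$, and suppose that its eigenvalues $\lambda_j$ are simple and differ from the $d_i$. They are the zeros of
\[
F(z)=1-\sum_i\frac{a_ic_i}{z-d_i},\qquad\text{and}\qquad\frac1{F(z)}=1+c^T(z-D-ac^T)^{-1}a .
\]
The right and left eigenvectors are $(\lambda_j-D)^{-1}a$ and $(\lambda_j-D)^{-1}c$, and their bilinear product is $F'(\lambda_j)$. Put $\rho_j=1/F'(\lambda_j)$, and let $\mathbf 1$ be the vector of ones. We obtain an eigenvector matrix $S$ with
\begin{equation}\label{eigvec}
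S=\CL(d,\lambda;a,\mathbf 1),\qquad S^{-T}=\CL(d,\lambda;c,\rho),\qquad c^TS=\mathbf 1^T .
\end{equation}

\begin{lemma}\label{secular}
Suppose that $D+ac^T$ is $K$-regular, that $\|D\|,\|a\|,\|c\|\le K$, and that $|\lambda_j-d_i|\ge1/K$ for all $i,j$. Then $\lambda$ and $\rho$ can be computed to within $\epsilon$ in $O(mL^6)$ operations and $O(mL^3)$ storage. They can also be computed in $O(m^2L^4)$ operations by an \emph{all-pairs version}, which makes $O(L)$ passes, each over all pairs from two lists of length $O(mL^3)$.
\end{lemma}
\begin{proof}
Let $\eta$ be a power of two of size $\nu^{-O(1)}$, to be chosen small, and put $\theta=\eta/(4K^3)$. The formulas for $F$ and $1/F$ show that $|F|\le1/(2\theta)$ at distance at least $\eta$ from the poles, and that $|F|\ge2\theta$ at distance at least $\eta$ from the zeros. Let $\hat F$ denote values of $F$ computed to within $\theta/100$. Let $q=O(L)$ be a power of two with $2^{-q}\le\theta^2/1000$.

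Start with four dyadic squares that cover $|z|\le K$. Repeatedly cut every remaining square into four, until the side is $\eta$. A square with side $h$ and center $o$ is discarded if
\begin{itemize}
\item[(i)] the $11\times11$ array of squares centered on it contains no pole, and
\item[(ii)] $|\hat F(o)|\ge\theta$, and $|\hat F(\zeta_t)-\hat F(o)|\le|\hat F(o)|/4$ at all $q$ points $\zeta_t=o+2he^{2\pi it/q}$.
\end{itemize}

\emph{A discarded square contains no zero.} By (i), $F$ is analytic and bounded by $1/(2\theta)$ on $|z-o|\le4h$. Hence $F(z)-F(o)=\sum_{k\ge1}\alpha_k((z-o)/2h)^k$ with $|\alpha_k|\le2^{-k}/(2\theta)$. Let $\mu=\max_t|F(\zeta_t)-F(o)|$. For $1\le k<q$, the $k$th discrete Fourier coefficient of these differences is $\alpha_k+\alpha_{k+q}+\cdots$. It follows that $|\alpha_k|\le\mu+2^{-q}/\theta$ for all $k\ge1$. For $|z-o|\le h$ we get
\[
|F(z)-F(o)|\le\mu+2^{-q}/\theta\le|\hat F(o)|/4+\theta/50+\theta/1000<|F(o)| .
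\]

\emph{Few squares remain.} Suppose that no zero or pole is within $R=C'Lh$ of $o$, where $C'$ is a large constant. On $|z-o|\le R/2$ the function $\log|F|$ is harmonic and of size $O(L)$. The gradient estimate for harmonic functions gives $|F'/F|=O(L/R)$ on $|z-o|\le R/4$. So $|F(\zeta_t)/F(o)-1|\le1/10$. Since $|F(o)|\ge2\theta$, the square is discarded. Thus $O(mL^2)$ squares remain at each of the $O(L)$ levels.

At the last level, drop the squares within $1/(2K)$ of a pole. The rest form $m$ well separated groups, each within $O(L\eta)$ of one zero, and we take one center from each group. A difference quotient with step $\sqrt\eta$ gives $F'(\lambda_j)$ with error $K^{O(1)}\sqrt\eta$. As a residue of $1/F$, the number $\rho_j$ has modulus at most $K^3$, so it is obtained with error $K^{O(1)}\sqrt\eta$ too. Choose $\eta$ to make these errors smaller than $\epsilon$.

Each level evaluates $F$ at $O(mL^3)$ points, only for squares that pass (i). Lemma~\ref{mult} with $\beta=1$ does this in $O(mL^5)$ operations. Test (i) and the final grouping are done by sorting. The all-pairs version does all three tasks directly.
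\end{proof}

Algorithm~\ref{update} performs a sequence of rank-one updates. Its outputs $S$ and $S'$ are stored by their generators, and $S'$ approximates $S^{-T}$. A call that is not a leaf needs six of the products in Lemma~\ref{mult}.

\begin{algorithm}[ht]
\caption{Function $[d'',S,S']=\textbf{UPDATE}(d,X,Y)$, diagonalizes $D+XY^T$.}\label{update}
\begin{algorithmic}[1]
\IF{$X$ and $Y$ have one column}
\STATE Compute $\lambda,\rho$ by Lemma~\ref{secular}, and return $\lambda$, $\CL(d,\lambda;X,\mathbf 1)$, $\CL(d,\lambda;Y,\rho)$.
\ENDIF
\STATE Split the columns in half: $X=[X_1,X_2]$, $Y=[Y_1,Y_2]$.
\STATE $[d',S_1,S_1']=\textbf{UPDATE}(d,X_1,Y_1)$.
\STATE $[d'',S_2,S_2']=\textbf{UPDATE}(d',\,S_1'^TX_2,\,S_1^TY_2)$.
\RETURN $d''$, $S_1S_2$, $S_1'S_2'$, with the products formed by \eqref{prod}.
\end{algorithmic}
\end{algorithm}

\subsection{High level strategy, single nonsymmetric matrix case}

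Form a binary tree of intervals. The root is $[1,n]$, and an interval $I$ with $m\ge2$ elements has its two halves $I_1,I_2$ as children. Algorithm~\ref{rschur} has a bandwidth parameter $b$ and two small parameters $\sigma,\tau$, which are fixed in Proposition~\ref{good}. All random objects are independent. For its second step we need only the following property, which is provided in Section~\ref{band}: $H$ has lower bandwidth $b$ and equals $Q_0^H(A+G/\nu+E)Q_0$, where $Q_0$ is unitary and both $E$ and the error in the computed $Q_0$ have norm $n^{O(1)}u$.

\begin{algorithm}[ht]
\caption{Function $[Q,T]=\textbf{RSCHUR}(A,b)$, computes a Schur form.}\label{rschur}
\begin{algorithmic}[1]
\STATE Form $A+G/\nu$, with $G$ random.
\STATE Reduce it by a unitary similarity $Q_0$ to a matrix $H$ of lower bandwidth $b$.
\STATE Let $H'=H+\sigma G_b$. For each internal node $I$, draw a random scalar $\xi_I$ and add $\sigma\xi_I$ to the diagonal entries of $H'$ indexed by $I_2$.
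\STATE $[d,V,W]=\textbf{TEAR}([1,n])$.
\STATE $[Q,R]=\textbf{QR}(Q_0V)$.
\RETURN $Q$ and the upper triangular part $T$ of $Q^HAQ$.
\end{algorithmic}
\end{algorithm}

At an internal node, write
\[
N=H'[I,I]=\begin{bmatrix}N_{11}&N_{12}\\N_{21}&N_{22}\end{bmatrix},\qquad
N_0=\begin{bmatrix}N_{11}&N_{12}\\0&N_{22}\end{bmatrix}.
\]
Only the last $r=\min(b,|I_1|)$ columns of $N_{21}$ can be nonzero. So $N-N_0=UJ^T$, where $J$ consists of $r$ columns of the identity. Restoring these columns one at a time could lead through defective matrices. We therefore first make them random, and then restore them. With random matrices $G_I,G',G''$ drawn at this node, put
\begin{equation}\label{path}
X^0=[G_I,\;U-G_I],\qquad Y^0=[J,\;J],\qquad X=X^0+\tau G',\qquad Y=Y^0+\tau G''.
\end{equation}

\begin{algorithm}[ht]
\caption{Function $[d,V,W]=\textbf{TEAR}(I)$, diagonalizes $H'[I,I]$; here $W$ approximates $V^{-T}$.}\label{tear}
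\begin{algorithmic}[1]
\STATE If $I=\{i\}$, return $H'_{ii},1,1$.
\STATE $[d^1,V^1,W^1]=\textbf{TEAR}(I_1)$ and $[d^2,V^2,W^2]=\textbf{TEAR}(I_2)$.
\STATE $Z_{ij}=\big((W^1)^TN_{12}V^2\big)_{ij}\big/(d^2_j-d^1_i)$.
\STATE $V_0=\begin{bmatrix}V^1&V^1Z\\0&V^2\end{bmatrix}$ and $W_0=\begin{bmatrix}W^1&0\\-W^2Z^T&W^2\end{bmatrix}$.
\STATE $[d,S,S']=\textbf{UPDATE}\big((d^1,d^2),\,W_0^TX,\,V_0^TY\big)$, with $X,Y$ from \eqref{path}.
\RETURN $d$, $V_0S$, $W_0S'$.
\end{algorithmic}
\end{algorithm}

In exact arithmetic, lines 3 and 4 of Algorithm~\ref{tear} diagonalize the block triangular matrix. The algorithm then follows a sequence of matrices $B_0,\dots,B_{2r}$, defined as follows. Let $x_k,y_k,x_k^0,y_k^0$ be the columns in \eqref{path}. The matrix $B_0$ is $N_0$ with its diagonal blocks replaced by the final matrices $B$ of the two children, where the final matrix of a leaf is its entry. For $1\le k\le2r$ put
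\[
B_k=B_{k-1}+x_ky_k^T,\qquad N_k=N_{k-1}+x_k^0(y_k^0)^T .
\]
Note that $N_{2r}=N$. Given $H$, none of these matrices depends on rounding errors.

\begin{proposition}\label{good}
There are fixed powers $\sigma,\tau,K$ of $\nu$, with $\sigma\le\nu^{-2}$, such that the following holds at all nodes with probability at least $1-p$. Every $B_k$ is $K$-regular and satisfies $\|B_k-N_k\|\le\sigma$. The spectra of $B_j$ and $B_k$ are at distance at least $1/K$ whenever $j\ne k$.
\end{proposition}
\begin{proof}
By Corollary~\ref{three}(a) and Lemma~\ref{pert}, $H$ is $K_0$-regular w.h.p., for a fixed power $K_0$ of $\nu$. Condition on $H$, and take $\sigma$ to be a power of $\nu$ with $\sigma\le1/(8K_0^2)$. Since $\|H'-H\|\le2\sigma$, the matrix $H'$ is always $2K_0^2$-regular, and $\|H'\|\le3$. Corollary~\ref{three}(c), applied conditionally on the shifts $\xi_I$, shows that each $H'[I,I]$ is $\nu^{O(1)}$-regular w.h.p.

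The shift $\xi_I$ translates the spectrum of $N_{22}$ and does not affect $N_{11}$. So these two spectra are at distance at least $\sigma\nu^{-5}$ w.h.p. The exact form of lines 3 and 4 then shows that $N_0$ is $\nu^{O(1)}$-regular.

For $k\le r$, the matrix $N_k$ is $N_0$ with $k$ columns replaced by fixed plus random vectors. For $k>r$ it is $N$ with $2r-k$ columns so replaced. All these matrices have norm at most $10$. By Corollary~\ref{three}(b), each is $K_1$-regular w.h.p., for a fixed power $K_1\ge1/\sigma$ of $\nu$.

Take $\tau=K_1^{-4}$. We have $\|x_ky_k^T-x_k^0(y_k^0)^T\|\le6\tau$, and there are at most $6n$ updates between a leaf and the root. So $\|B_k-N_k\|\le36n\tau\le1/(4K_1^2)$, and $B_k$ is $2K_1^2$-regular for all values of the matrices $G',G''$. The $k$th columns of $G'$ and $G''$ are independent of $B_0,\dots,B_{k-1}$. Apply Lemma~\ref{sep} to $B_{k-1}$, with $z$ equal to each eigenvalue of each $B_j$, $j<k$. This gives the separation. We have used fewer than $100n^3$ events, each failing with probability at most $\nu^{-5}$.
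\end{proof}

\subsection{Correctness in floating point arithmetic}

\begin{theorem}\label{correct}
For every $A$ with $\|A\|\le1$ and every $b$, \textbf{RSCHUR} with $O(L)$ bits of precision satisfies \eqref{goal} with probability at least $1-p$.
\end{theorem}
\begin{proof}
Assume the conclusions of Proposition~\ref{good}, and run every subroutine to within $\epsilon$. At a node, let $a_k,c_k$ be the computed inputs of the $k$th rank-one step. Let $D_k$ be the computed diagonal matrix after that step, with $D_0=\diag(d^1,d^2)$.

We define exact matrices $V_k$ for the analysis, and put hats on the computed eigenvector matrices. At a leaf of the tree $V=1$. At an internal node, $V_0$ is given by line 4 in terms of the computed $Z$ and the final exact matrices $V^1,V^2$ of the children. For $k\ge1$, $V_k$ is $V_{k-1}$ times the exact eigenvector matrix \eqref{eigvec} of $D_{k-1}+a_kc_k^T$. Put
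\[
\tilde B_k=V_kD_kV_k^{-1},\qquad\tilde x_k=V_{k-1}a_k,\qquad\tilde y_k=V_{k-1}^{-T}c_k .
\]

We use induction in the order of execution. The hypothesis is that all errors met so far have norm at most $K^{-3}$. These errors are $\tilde B_k-B_k$, $\tilde x_k-x_k$, $\tilde y_k-y_k$, and the matrices $\Delta,\Delta'$ of Step 2. We show that these errors, and the next one, are then at most $K^{O(1)}\epsilon$, with an exponent that does not depend on the position in the computation. This closes the induction when $\epsilon$ is a sufficiently small power of $1/K$.

\emph{Step 1: the bases are well conditioned.} For $k\ge1$, the columns $v_j$ of $V_k$ are eigenvectors of $\tilde B_{k-1}+\tilde x_k\tilde y_k^T$, which is within $1/(4K^2)$ of $B_k$. By Lemma~\ref{pert}, its eigenvalues $\lambda_j$ are within $1/(4K)$ of those of $B_k$. They are therefore at distance at least $3/(4K)$ from $\Lambda(B_{k-1})$, and $\|(\lambda_j-\tilde B_{k-1})^{-1}\|\le2K^2$. By \eqref{eigvec},
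\[
v_j=(\lambda_j-\tilde B_{k-1})^{-1}\tilde x_k,\qquad\tilde y_k^Tv_j=1 .
\]
Since $\|\tilde x_k\|\le6$ and $\|\tilde y_k\|\le3$, we get $1/3\le\|v_j\|\le12K^2$. Lemma~\ref{pert} and \eqref{rows} now give
\begin{equation}\label{Vbound}
\|V_k\|,\ \|V_k^{-1}\|\le K^3\qquad(k\ge1).
\end{equation}
This bound does not involve $V_{k-1}$, so the scaling of the eigenvectors cannot drift.

The entries of $d^1$ and $d^2$ are within $1/(4K)$ of distinct eigenvalues of $B_0$. With \eqref{Vbound} for the children, this gives $\|Z\|,\|V_0\|,\|V_0^{-1}\|\le K^{O(1)}$. The entries of $D_j$ and $D_k$ are at distance at least $1/(2K)$ for $j\ne k$. It follows that each rank-one step satisfies the hypotheses of Lemma~\ref{secular}, with $K^{O(1)}$ in place of $K$.

\emph{Step 2: relative errors add.} Consider a call of \textbf{UPDATE} that covers steps $i+1,\dots,j$. Regard its outputs as the exact Cauchy-like matrices defined by the computed data, and write them as
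\[
S=V_i^{-1}(I+\Delta)V_j,\qquad S'=V_i^T(I+\Delta')V_j^{-T}.
\]
We treat $S$. The argument for $S'$ is the same, with each $V$ replaced by $V^{-T}$.

First we bound the generators. Measure a column $x$ of the left generator by $\|V_ix\|$, and a column $y$ of the right generator by $\|V_j^{-T}y\|$. For a single step these are at most $K^{O(1)}$. Rule \eqref{prod} either leaves the vectors $V_ix$ and $V_j^{-T}y$ unchanged, or multiplies them by $I+\Delta_1$ or $(I+\Delta_2)^T$ and adds an error $K^{O(1)}\epsilon$. Here $\Delta_1,\Delta_2$ belong to the two subcalls. Over $O(\log n)$ levels the bound at most doubles. So Lemma~\ref{mult} applies throughout with a uniform bound $K^{O(1)}$.

For a single step, $\|\Delta\|\le K^{O(1)}\epsilon$ by Lemma~\ref{secular}. Otherwise $S=S_1S_2+E$, where $E$ comes only from the errors in the two newly computed blocks of generators, so that $\|E\|\le K^{O(1)}\epsilon$. Therefore
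\[
I+\Delta=(I+\Delta_1)(I+\Delta_2)+V_iEV_j^{-1}.
\]

In the same way, write the dense matrices in lines 4 and 6 of \textbf{TEAR} as $\hat V=(I+\Delta)V$ and $\hat W=(I+\Delta')V^{-T}$, where $V=V_0$ or $V_{2r}$. Up to a new error $K^{O(1)}\epsilon$, the factor $I+\Delta$ in line 4 is the direct sum of those of the children. The factor in line 6 is the product of those of $\hat V_0$ and $S$. The same holds for $\Delta'$. Each new error enters once, and there are $O(n^2)$ of them. So every $\Delta$ and $\Delta'$ has norm at most $(1+K^{O(1)}\epsilon)^{O(n^2)}-1\le K^{O(1)}\epsilon$.

\emph{Step 3: backward errors add.} The vector $a_k$ is obtained from $x_k$ by multiplication with $\hat W_0^T$ and with $O(\log n)$ matrices $S'^T$. The bases telescope, so $\tilde x_k$ is $x_k$ multiplied by $O(\log n)$ factors $(I+\Delta')^T$, up to an error $K^{O(1)}\epsilon$. Hence $\|\tilde x_k-x_k\|\le K^{O(1)}\epsilon$, and similarly for $\tilde y_k$. Since
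\[
\tilde B_k=\tilde B_{k-1}+\tilde x_k\tilde y_k^T+V_k\big(D_k-\diag(\lambda)\big)V_k^{-1},
\]
each step increases $\|\tilde B_k-B_k\|$ by at most $K^{O(1)}\epsilon$.

The diagonal blocks of $\tilde B_0$ are the final matrices $\tilde B$ of the children. Its upper right block is $V^1(Z\diag(d^2)-\diag(d^1)Z)(V^2)^{-1}$. By line 3, this is $(I+\Delta')^TN_{12}(I+\Delta)$ up to an error $K^{O(1)}\epsilon$, where $\Delta'$ and $\Delta$ belong to the first and second child. Summing over the tree gives $\|\tilde B_k-B_k\|\le K^{O(1)}\epsilon$, which completes the induction.

\emph{Step 4: the Schur form.} Let $\tilde B=VDV^{-1}$ be the final matrix at the root. Then $\|Q_0\tilde BQ_0^H-A\|\le1/\nu+3\sigma+K^{O(1)}\epsilon$. The last QR factorization gives an exactly unitary $Q$, close to the computed one, with $QR=(I+\Delta)Q_0V$ and $\|\Delta\|\le K^{O(1)}\epsilon$. The matrix
\[
A'=(I+\Delta)Q_0\tilde BQ_0^H(I+\Delta)^{-1}=Q\,(RDR^{-1})\,Q^H
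\]
is within $2/\nu$ of $A$, and $Q^HA'Q$ is upper triangular. So the part of $Q^HAQ$ that we discard has Frobenius norm at most $2\sqrt n/\nu\le\delta/10$. The remaining rounding errors are $n^{O(1)}u$.
\end{proof}

The proof also shows that $Q_0V$ is a polynomially conditioned eigenvector matrix of a matrix within $\delta$ of $A$, so eigenvectors cost nothing extra. If a subroutine exceeds its stated operation count or storage, which can happen only when the conclusions of Proposition~\ref{good} fail, we stop. The cost bounds below thus hold on every run.

\subsection{Pencils, Hermitian matrices and the SVD}

\begin{corollary}\label{four}
Let $A,B$ be $n\times n$, with norms at most $1$. Each of the following can be computed, with probability at least $1-p$, with backward error and loss of unitarity at most $\delta$: a generalized Schur form of $A-\lambda B$; a unitary diagonalization of $A$, if it is Hermitian; and the SVD of $A$. Each takes one call of \textbf{RSCHUR} with tolerance $\nu^{-O(1)}$, and $O(1)$ multiplications and QR factorizations.
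\end{corollary}
\begin{proof}
Let $B'=B+G/\nu$. By Lemma~\ref{cols}, $\|B'^{-1}\|\le K=\nu^{O(1)}$ w.h.p. To invert $B'$ with our two kernels we use a device from \cite{NBG}. Let $\left[\begin{smallmatrix}B'\\tI\end{smallmatrix}\right]=\left[\begin{smallmatrix}Q_1\\Q_2\end{smallmatrix}\right]R$ be a thin QR factorization. Then $t^{-1}Q_2Q_1^H=(B'^HB'+t^2I)^{-1}B'^H$. The computed value differs from $B'^{-1}$ by $K^{O(1)}(t^2+u/t)$, which is negligible for $t=\sqrt u$. Compute a Schur form $B'^{-1}A\approx ZTZ^H$, after scaling by $1/(2K)$, with tolerance $\delta/K^2$. Then factor $B'Z=QR$. We have $B\approx QRZ^H$ and $A\approx Q(RT)Z^H$ to within $\delta$. The pencil need not be regular.

If $A$ is Hermitian, a Schur form with tolerance $\delta'$ has $\|T-T^H\|=O(\delta')$. So $T$ is within $O(\sqrt n\delta')$ of the real part of its diagonal.

For the SVD let $A'=A+G/\nu$, so that $\|A'^{-1}\|\le K$ w.h.p. Diagonalize $A'^HA'\approx V\Sigma^2V^H$ to within $\delta/K^3$, and put $U=A'V\Sigma^{-1}$. Then $\|U^HU-I\|=O(\delta/K)$ and $\|A'-U\Sigma V^H\|=O(\delta/K^3)$.
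\end{proof}

\subsection{Related work}

\paragraph{Spectral divide-and-conquer.}
The rank-revealing factorization used in \cite{BDD} was analyzed more sharply in \cite{BDDR}; our algorithm does not need it. Banks, Garza-Vargas, Kulkarni and Srivastava \cite{BGVKS} proved that a small Gaussian perturbation makes every matrix regular, and derived the first row of Table~\ref{cmp}. We follow their strategy of perturbing the input, and Corollary~\ref{three}(a) is a version of their theorem. Demmel, Dumitriu and Schneider \cite{DDS} extended the approach to pencils. Shah \cite{Shah} reached $O(L)$ bits for Hermitian matrices. Colbrook \cite{Col1} reached $O(L)$ bits in general, with $O(n^3L^2)$ operations, answering Problem~3.3 of \cite{Simons}. He too bounds the conditioning of all subproblems directly from the regularized input. With fast multiplication, the algorithm of \cite{BGVKS} moves fewer than $n^3/\sqrt M$ words once $n^2/M$ exceeds a power of $L$, but at its higher precision.

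\paragraph{Tearing.}
For symmetric tridiagonal matrices, tearing is due to Cuppen \cite{Cup}. Gu and Eisenstat \cite{GE} proposed to accelerate it with the fast multipole method, and Sobczyk \cite{Sob} proved an $O(n^{\omega_0}\log n+n^2\,\mathrm{polylog}(n/\delta))$ bound for Hermitian matrices in exact arithmetic. Block tridiagonal matrices were treated by successive rank-one updates in \cite{GWM}. Dongarra and Sidani \cite{DS} applied tearing to Hessenberg matrices, and Jessup \cite{Jes} described the obstacles. Colbrook's deterministic regularization \cite{Col2}, which takes $O(n^3\,\mathrm{polylog}(n/\delta))$ exact operations, also uses sequences of rank-one updates and separates two blocks by a scalar shift.

\paragraph{Condensed forms.}
For symmetric matrices, communication-avoiding band reduction is developed in \cite{BDD,BDK,SBDH}. Mohanty \cite{Moh} attains the bandwidth lower bound for Hessenberg reduction when $n\ge M^{3/2}$. Our communication-optimal algorithms stop at block Hessenberg form, which avoids such a restriction.

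\paragraph{Our algorithm.}
Several tools are borrowed. Fractional moments of resolvents come from localization theory \cite{AM}. The tree method is a simple form of the fast multipole method \cite{GR}. Combining displacement structure with fast multiplication goes back to \cite{BJS}, and root finding by subdivision to Weyl \cite{Weyl}. What we believe to be new is the simultaneous regularization of all the torn matrices, the additive error analysis, and the resulting bounds.

\section{Band Reduction}\label{band}

We use two ways of carrying out line 2 of Algorithm~\ref{rschur}.

The first is the usual \emph{panel reduction}. Partition the matrix into $b\times b$ blocks. For $j=1,2,\dots$, annihilate the blocks below block $(j+1,j)$ in pairs along a binary tree, each by the QR factorization of a $2b\times b$ matrix, leaving block $(j+1,j)$ triangular. Apply each unitary factor to two block rows and two block columns, and accumulate it in $Q_0$. This takes $O((n/b)^3)$ block operations. It consists of $O(n^2)$ unitary transformations, each applied with error $n^{O(1)}u$, so it has the required backward stability. Its one-sided analogue is the communication-avoiding QR factorization of \cite{DGHL}.

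The second way is needed only with fast multiplication. It is a block form of bulge chasing \cite{Schw}, with updates delayed recursively. Compare Sch\"onhage's reduction of Hermitian matrices \cite{Sch} and the multishift sweeps of \cite{BBM}.

\begin{lemma}\label{halve}
If $\omega_0>2$, a backward stable reduction to lower bandwidth $2b$ takes $O(n^{\omega_0}\log(2n/b))$ operations.
\end{lemma}
\begin{proof}
A block Hessenberg matrix with blocks of order $2b'$ has three block subdiagonals with respect to blocks of order $b'$. It therefore suffices to pass from $w$ to $w-1$ block subdiagonals, for $w\in\{2,3\}$, in $O(n^{\omega_0})$ operations.

Sweep $j=1,2,\dots$ consists of rotations $(j,s)$, $s=1,2,\dots$. Rotation $(j,s)$ is a unitary similarity on block indices $i-1$ and $i$, where $i=j+sw$. It annihilates block $(i,c)$ against block $(i-1,c)$, where $c=j$ if $s=1$ and $c=i-w-1$ otherwise. It creates one bulge, at $(i+w,i-1)$, which the next rotation removes.

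A rotation is determined by the principal submatrix on its \emph{window} $[i-w-1,i]$, and rotations with disjoint windows may be interchanged. If the windows of $(j,s)$ and $(j',s')$ meet and $j<j'$, then $s-s'\le(j'-j+1)/w+1\le2(j'-j)$. So, with $t=s+2j$, any order that respects the componentwise order on the pairs $(j,t)$ is valid.

The windows of a $q\times q$ square of pairs $(j,t)$ lie in an interval of $O(q)$ blocks. Process the square on that principal submatrix, by treating its four quadrants recursively in lexicographic order. Each quadrant returns the product of its rotations, which is then applied to the rest of the submatrix and accumulated. The cost satisfies $T(q)=4T(q/2)+O((qb')^{\omega_0})$. For $q=O(n/b')$ it is $O(n^{\omega_0})$.

The error in a returned product satisfies $e(q)\le O(e(q/2))+n^{O(1)}u$, so it is $n^{O(1)}u$. The computation is thus a sequence of exact rotations and annihilations, interrupted by $O(n^2)$ perturbations of this size, and each annihilated block is also of this size. These operations do not increase Frobenius norms. Hence the backward error is $n^{O(1)}u$, and so are the entries left outside the band, which we set to zero.
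\end{proof}

\section{Communication Bounds for Computing the Schur Form}\label{cost}

\subsection{Lower bounds}

The algorithms of Theorems~\ref{seq} and~\ref{par} multiply dense $n\times n$ matrices conventionally, so the lower bounds of Section~\ref{intro} apply to them. They are optimal in this sense, which is also the sense of \cite{BDD}. We claim no lower bound that is independent of the algorithm.

The upper bounds use the following counts. The tree has $O(n/m)$ nodes of size about $m$. Outside \textbf{UPDATE}, a node performs $O(1)$ products of order $m$, including the explicit formation of $S$ and $S'$. Inside, it makes $O(r/\beta)$ calls with about $\beta$ columns for each power of two $\beta\le2r$, where $r\le\min(b,m)$. By Lemma~\ref{mult}, a call with $r$ columns, together with its subcalls but without the rank-one steps, takes
\begin{equation}\label{upd}
\begin{cases}
O(m^2r\log2r)&\text{operations with the dense method and }\omega_0=3,\\
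O(m^2r)&\text{operations with the dense method and }\omega_0<3,\\
O(mr^{\omega_0-1}L^2)&\text{operations with the tree method and }\omega_0>2.
\end{cases}
\end{equation}
With the first version of Lemma~\ref{secular}, all rank-one steps together take $O(n^2L^6)$ operations.

\subsection{Upper bounds: sequential case}

As in \cite{BDD}, a message moves at most $M$ contiguous words, and matrices are stored in contiguous blocks of order $\Theta(\sqrt M)$. We assume that $M$ exceeds an absolute constant.

\begin{theorem}\label{seq}
Let $L=O(n^{1/25})$ and $M\le n^2$. A Schur form satisfying \eqref{goal} with probability at least $1-p$ can be computed with $O(L)$ bits of precision, using
\[
O(n^3)\ \text{operations},\qquad O\Big(\frac{n^3}{\sqrt M}\Big)\ \text{words},\qquad O\Big(\frac{n^3}{M^{3/2}}\Big)\ \text{messages}.
\]
With conventional multiplication only, the same communication bounds hold and the operation count is $O(n^3+n^2\sqrt M\log M)$.
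\end{theorem}
\begin{proof}
Take $b=\lfloor c\sqrt M\rfloor$ for a small constant $c$, and use panel reduction and the dense method. For the rank-one steps, use the all-pairs version if $M\le n^{3/2}$, and the first version otherwise. Theorem~\ref{correct} gives the accuracy. We may assume that $n$ is large.

\emph{Arithmetic.} The reduction, the final QR factorization and the dense products take $O(n^3)$ operations. By \eqref{upd}, the Cauchy-like products take $O(n^2b\log2b)$ operations. They take $O(n^2b)$ if their $\beta\times\beta$ blocks, which fit in fast memory, are multiplied by Strassen's method. The rank-one steps take $O(n^2bL^4)$ operations when $M\le n^{3/2}$, and $O(n^2L^6)$ otherwise. Both counts are $O(n^3)$.

\emph{Communication.} It suffices to count messages. The reduction and all other dense operations need $O((n/b)^3)$. Leave aside for the moment the workspace of the rank-one steps. Then each maximal subtree with $m\le b$ is processed in fast memory with $O(1)$ messages.

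Consider \textbf{UPDATE} at a node with $m>b$, and store the generators by rows. If the $O(m\beta)$ words of a call do not fit in fast memory, cut the generators into tiles of $\Theta(M/\beta)$ rows. The call then needs $O((m\beta/M)^2)$ messages of its own. Summing over the $O(b/\beta)$ calls for each $\beta\le2b$ gives $O(m^2/M)$. There are $O(1+mb/M)=O(m^2/M)$ maximal calls that do fit, and each needs $O(1)$ messages. The sum over the tree is $O(n^2/M)$.

If $M>n^{3/2}$, the $O(nL^3)$ workspace of a rank-one step fits in fast memory. If $M\le n^{3/2}$, a step whose workspace does not fit needs $O(L(mL^3/M)^2)$ messages, by tiling each all-pairs pass. This count covers saving and restoring the fast memory. There are $O(b)$ steps at a node, so the total is $O(n^2L^7/M^{3/2})=O(n^3/M^{3/2})$.
\end{proof}

\begin{theorem}\label{obl}
Let $L=O(n^{1/25})$. There is a version of \textbf{RSCHUR} that does not depend on $M$, performs $O(n^3)$ operations, and moves $O(n^3/\sqrt M)$ words in an ideal cache of any size $M\le n^2$ with lines of one word.
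\end{theorem}
\begin{proof}
Take $b=n$, so that there is no band reduction. Use the first version of Lemma~\ref{secular}, and the cache-oblivious multiplication and QR algorithms of \cite{FLPR,FW}, which move $O(n^3/\sqrt M)$ words. Use the dense method, visiting the blocks in recursive quadrant order and multiplying them by Strassen's method. The operation count follows from \eqref{upd}.

Consider a node that does not fit in the cache. For $\beta\ge\sqrt M$, a Strassen product of order $\beta$ moves $O((\beta/\sqrt M)^{\omega_0}M)$ words, and the node performs $O((m/\beta)^3)$ of them. For $\beta<\sqrt M$, the calls that do not fit move $O((m/\beta)(m\beta)^2/M)$ words in all. Both sums over $\beta$ are geometric, and they total $O(m^3/\sqrt M)$. The maximal calls that fit move $O(m^2)$ words in all. Finally, if $\sqrt M\le n/L^6$, the traffic caused by the rank-one steps is bounded by their operation count, $O(n^2L^6)=O(n^3/\sqrt M)$. Otherwise $M=\Omega(n^{3/2})$ and their workspace fits.
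\end{proof}

\subsection{Upper bounds: parallel case}

We use a $\sqrt P\times\sqrt P$ grid of processors with $O(n^2/P)$ memory each, and a blocked layout with $b=n/\sqrt P$. For simplicity, $\sqrt P\ge2$ is a power of two that divides $n$. Any two processors can exchange a message, and costs are counted along the critical path.

\begin{theorem}\label{par}
Let $L=O(n^{1/25})$ and $P\le n^2/L^6$. Then \textbf{RSCHUR} can be run with $O(n^3\log P/P)$ operations and $O(n^2\log P/\sqrt P)$ words. It needs $O(\sqrt P\log P)$ messages if $P\le n/L^3$, and $O(\sqrt P\log P+nL\log^2P/\sqrt P)$ messages otherwise.
\end{theorem}
\begin{proof}
In a \emph{block step}, each processor handles $O(1)$ messages of $O(b^2)$ words and performs $O(b^3)$ operations. One panel of the reduction, or of a QR factorization, takes $O(\log P)$ block steps: a tree of factorizations, broadcasts along rows and columns, and trees of updates. So these stages take $O(\sqrt P\log P)$ block steps.

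A node of size $m\ge2b$ runs on the $(m/b)\times(m/b)$ subgrid that holds its diagonal block. Nodes of equal size run concurrently. The dense products of such a node take $O((m/b)\log P)$ block steps \cite[Section 4.3]{BDD}. A subtree of size $b$ is processed locally, using Strassen's method, in $O(b^3+b^2L^6)=O(b^3\sqrt P)$ operations.

Generators are stored in slices of $b$ rows on the diagonal processors. A Cauchy-like product with $\beta$ columns consists of broadcasts along rows and columns, local products and a reduction. It takes $O(\log P)$ messages of $O(b\beta)$ words, and $O(b^2\beta+b\beta\log P)$ operations.

Suppose that $P\le n/L^3$, and let $\beta_0=b^2/m\ge L^3$. There are $O(m/b)$ calls of \textbf{UPDATE} with more than $\beta_0$ columns, and we distribute them as just described. Each of the $O(m/b)$ maximal remaining calls is gathered on one processor, where its data and workspace occupy $O(m\beta_0+mL^3)=O(b^2)$ words. With the tree method and Strassen's multiplication it takes
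\[
O(m\beta_0^{1.81}L^2+m\beta_0L^6)=O(b^{2.81}L^2+b^2L^6)=O(b^3)
\]
operations, because $b\ge\sqrt n$. So a node takes $O((m/b)\log P)$ block steps. The sum over $m=2b,4b,\dots,n$ is $O(\sqrt P\log P)$.

Suppose that $P>n/L^3$. Now distribute all the calls, and use the all-pairs version of Lemma~\ref{secular}. Its lists are stored in slices of $O(bL^3)=O(b^2)$ words. A pass is organized like a Cauchy-like product. After it, the remaining squares are packed evenly by a prefix sum and $O(\log P)$ rounds of routing. A rank-one step thus takes $O(L\log P)$ messages of $O(bL^3)$ words, and $O(b^2L^4\log P)$ operations. There are $O(b)$ steps on each of $O(\log P)$ levels. They take $O(bL\log^2P)$ messages, $O(b^2L^4\log^2P)$ words and $O(b^3L^4\log^2P)$ operations, and they dominate the Cauchy-like products. Since $\sqrt P=\Omega(L^{11})$ and $\log P=O(L)$, the stated bounds follow.
\end{proof}

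\subsection{Upper bounds: fast matrix multiplication}

\begin{theorem}\label{fast}
Suppose that the two kernels of Section~\ref{intro} cost $O(n^{\omega_0})$, where $2<\omega_0\le3$. For all $\delta,p\in(0,1/2)$, a Schur form satisfying \eqref{goal} with probability at least $1-p$ can be computed with $O(L)$ bits of precision in
\[
O(n^{\omega_0}\log L+n^2L^6)
\]
operations. For $\omega_0=3$ the count is $O(n^3+n^2L^6)$.
\end{theorem}
\begin{proof}
Take $b=2\lceil n/L^3\rceil$, and use the tree method and the first version of Lemma~\ref{secular}. The band reduction takes $O(n^{\omega_0}\log L)$ operations by Lemma~\ref{halve}, or $O(n^3)$ by panel reduction. The dense products take $O(n^{\omega_0})$, and the rank-one steps take $O(n^2L^6)$. By \eqref{upd}, the Cauchy-like products take $O(nb^{\omega_0-1}L^2\log L)$. This is $O(n^{\omega_0})$ if $n\ge L^3$, and $O(nL^3)$ otherwise.
\end{proof}

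By Corollary~\ref{four}, Theorems~\ref{seq}--\ref{fast} also hold for pencils, Hermitian matrices and the SVD.

\section{Conclusions}\label{conc}

The Schur form of an arbitrary matrix or pencil can be computed, with logarithmic precision, within a constant factor of the arithmetic, bandwidth and latency costs of conventional matrix multiplication. On a sequential machine this holds for every fast memory size. The accuracy affects only the word length and terms of lower order.

We have not proved the following. First, we do not know whether the factor $\log L$ in Theorem~\ref{fast} can be removed; it comes only from the band reduction. Second, the parallel latency in Theorem~\ref{par} exceeds $\sqrt P\log P$ by a polylogarithmic factor when $n/L^3<P<nL\log P$, and we have not treated $P>n^2/L^6$. Third, the cache-oblivious result concerns bandwidth only.

Finally, these are asymptotic results. The algorithms are randomized, they return a complex Schur form even for real input, and we have not tried to optimize the constant in the $O(L)$ bits of precision, which our proof makes large. We have not implemented them. Whether tearing with these safeguards is useful in double precision remains to be seen.

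\begin{thebibliography}{99}\small
\bibitem{AM} M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} 157, 1993.
\bibitem{Simons} N. Amsel et al. Linear systems and eigenvalue problems: open questions from a Simons workshop. arXiv:2602.05394, 2026.
\bibitem{BDD} G. Ballard, J. Demmel, and I. Dumitriu. Minimizing communication for eigenproblems and the singular value decomposition. arXiv:1011.3077, 2010.
\bibitem{BDDR} G. Ballard, J. Demmel, I. Dumitriu, and A. Rusciano. A generalized randomized rank-revealing factorization. arXiv:1909.06524, 2019.
\bibitem{BDHS} G. Ballard, J. Demmel, O. Holtz, and O. Schwartz. Minimizing communication in numerical linear algebra. \emph{SIAM J. Matrix Anal. Appl.} 32, 2011.
\bibitem{BDK} G. Ballard, J. Demmel, and N. Knight. Avoiding communication in successive band reduction. \emph{ACM Trans. Parallel Comput.} 1, 2015.
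\bibitem{BGVKS} J. Banks, J. Garza-Vargas, A. Kulkarni, and N. Srivastava. Pseudospectral shattering, the sign function, and diagonalization in nearly matrix multiplication time. \emph{Found. Comput. Math.} 23, 2023.
\bibitem{BJS} A. Bostan, C.-P. Jeannerod, and \'E. Schost. Solving structured linear systems with large displacement rank. \emph{Theoret. Comput. Sci.} 407, 2008.
\bibitem{BBM} K. Braman, R. Byers, and R. Mathias. The multishift QR algorithm. Part I. \emph{SIAM J. Matrix Anal. Appl.} 23, 2002.
\bibitem{Col1} M. J. Colbrook. Schur decomposition with logarithmic precision in cubic time up to logarithmic factors. arXiv:2611.29923, 2026.
\bibitem{Col2} M. J. Colbrook. Deterministic regularisation of the nonsymmetric eigenproblem. arXiv:2611.28614, 2026.
\bibitem{Cup} J. J. M. Cuppen. A divide and conquer method for the symmetric tridiagonal eigenproblem. \emph{Numer. Math.} 36, 1981.
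\bibitem{DDH} J. Demmel, I. Dumitriu, and O. Holtz. Fast linear algebra is stable. \emph{Numer. Math.} 108, 2007.
\bibitem{DDHK} J. Demmel, I. Dumitriu, O. Holtz, and R. Kleinberg. Fast matrix multiplication is stable. \emph{Numer. Math.} 106, 2007.
\bibitem{DDS} J. Demmel, I. Dumitriu, and R. Schneider. Generalized pseudospectral shattering and inverse-free matrix pencil diagonalization. arXiv:2306.03700, 2023.
\bibitem{DGHL} J. Demmel, L. Grigori, M. Hoemmen, and J. Langou. Communication-optimal parallel and sequential QR and LU factorizations. \emph{SIAM J. Sci. Comput.} 34, 2012.
\bibitem{DS} J. Dongarra and M. Sidani. A parallel algorithm for the nonsymmetric eigenvalue problem. \emph{SIAM J. Sci. Comput.} 14, 1993.
\bibitem{FW} J. Frens and D. Wise. QR factorization with Morton-ordered quadtree matrices for memory re-use and parallelism. \emph{PPoPP}, 2003.
\bibitem{FLPR} M. Frigo, C. Leiserson, H. Prokop, and S. Ramachandran. Cache-oblivious algorithms. \emph{FOCS}, 1999.
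\bibitem{GWM} W. Gansterer, R. Ward, and R. Muller. An extension of the divide-and-conquer method for a class of symmetric block-tridiagonal eigenproblems. \emph{ACM Trans. Math. Software} 28, 2002.
\bibitem{GR} L. Greengard and V. Rokhlin. A fast algorithm for particle simulations. \emph{J. Comput. Phys.} 73, 1987.
\bibitem{GE} M. Gu and S. Eisenstat. A divide-and-conquer algorithm for the symmetric tridiagonal eigenproblem. \emph{SIAM J. Matrix Anal. Appl.} 16, 1995.
\bibitem{Hig} N. J. Higham. \emph{Accuracy and Stability of Numerical Algorithms}. SIAM, second edition, 2002.
\bibitem{HK} J.-W. Hong and H. T. Kung. I/O complexity: the red-blue pebble game. \emph{STOC}, 1981.
\bibitem{ITT} D. Irony, S. Toledo, and A. Tiskin. Communication lower bounds for distributed-memory matrix multiplication. \emph{J. Parallel Distrib. Comput.} 64, 2004.
\bibitem{Jes} E. R. Jessup. A case against a divide and conquer approach to the nonsymmetric eigenvalue problem. \emph{Appl. Numer. Math.} 12, 1993.
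\bibitem{Moh} S. K. Mohanty. I/O efficient algorithms for matrix computations. arXiv:1006.1307, 2010.
\bibitem{NBG} Y. Nakatsukasa, Z. Bai, and F. Gygi. Optimizing Halley's iteration for computing the matrix polar decomposition. \emph{SIAM J. Matrix Anal. Appl.} 31, 2010.
\bibitem{Pan} V. Y. Pan. \emph{Structured Matrices and Polynomials}. Birkh\"auser, 2001.
\bibitem{Sch} A. Sch\"onhage. Unit\"are Transformationen gro{\ss}er Matrizen. \emph{Numer. Math.} 20, 1973.
\bibitem{Schw} H. R. Schwarz. Tridiagonalization of a symmetric band matrix. \emph{Numer. Math.} 12, 1968.
\bibitem{Shah} R. Shah. Hermitian diagonalization and its discontents. \emph{SODA}, 2025.
\bibitem{Sob} A. Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. arXiv:2410.21550, 2024.
\bibitem{SBDH} E. Solomonik, G. Ballard, J. Demmel, and T. Hoefler. A communication-avoiding parallel algorithm for the symmetric eigenvalue problem. arXiv:1604.03703, 2016.
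\bibitem{Weyl} H. Weyl. Randbemerkungen zu Hauptproblemen der Mathematik. \emph{Math. Z.} 20, 1924.
\end{thebibliography}

\end{document}
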